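\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\sech}{sech}
\title[Low-temperature scaling of the Parisi measure]{Low-temperature scaling of the Parisi measure of the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the low-temperature behavior of the Parisi measure of the Sherrington--Kirkpatrick model in every external field. Whenever replica symmetry is broken, its density is comparable to $\beta^{-1}(1-q)^{-3/2}$ with absolute constants, and its upper atom has mass greater than $\sqrt2-1$. At zero temperature the order parameter has interval support and diverges like $c_*(1-q)^{-1/2}$ for a universal constant $c_*$, as predicted by Pankov. As $\beta\to\infty$, the mass of the upper atom and its rescaled position converge to limits that do not depend on the field. The proof classifies the blow-ups of the Parisi equations at $q=1$ by means of an entropy inequality.
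\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The free energy of the Sherrington--Kirkpatrick (SK) model \cite{SK} is given by a variational problem over probability measures on $[0,1]$. The formula was proposed by Parisi \cite{Parisi} and proved by Guerra \cite{Guerra} and Talagrand \cite{Talagrand}. Auffinger and W.-K.\ Chen \cite{ACunique} showed that its minimizer, the Parisi measure, is unique. As the temperature decreases, the mass of this measure accumulates at the overlap $q=1$. Its shape near that point is the subject of this paper.

The qualitative form of the measure is known at every positive temperature. Auffinger and W.-K.\ Chen \cite{ACprop} proved smoothness on intervals contained in the support, and Zhou \cite{Zhou} obtained interval support near the critical temperature. Lopatto then proved interval support throughout the low-temperature phase at zero field \cite{L0} and at every positive field \cite{L}. The latter paper, which is our starting point, shows that the density is smooth and positive. It also shows that the upper atom has mass greater than $3/8$ at positive field and greater than $\sqrt2-1$ at zero field.

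Less is known as the temperature tends to zero. Auffinger, W.-K.\ Chen, and Zeng \cite{ACZ} proved that the zero-temperature measure has infinite support. At zero field, H.-B.\ Chen \cite{Chen} proved that it has a smooth density and support $[0,1)$; see also \cite{OAI}. He further placed the upper atom at distance between $\beta^{-2}$ and $2\beta^{-2}$ from $1$, and studied subsequential limits of its mass, leaving convergence open. These results do not cover zero temperature in a field, and they do not give the asymptotic shape of the density.

The physics literature makes precise predictions. Following the approximate scaling hypothesis of Parisi and Toulouse \cite{PT}, Pankov \cite{Pankov} found a self-similar solution of the Parisi equations. Using a numerical stability analysis, he argued that it describes the true solution near $q=1$ at low temperature. Numerical work also indicates that the mass of the upper atom converges as $\beta\to\infty$ \cite{CR,Pankov}. We prove both predictions, for every field.

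\subsection{Main results}

We use the Gibbs weight
\[
 \exp\Bigl(\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}s_is_j+\beta H\sum_is_i\Bigr),\qquad s\in\{-1,1\}^N,
\]
with independent standard Gaussian $g_{ij}$ and $H\ge0$. The field of \cite{L} is $h=\beta H$. For a probability measure $\nu$ on $[0,1]$, put $\gamma(q)=\beta\nu([0,q])$ and solve
\begin{equation}\label{eq:pde}
 \Phi_q=-\tfrac12(\Phi_{xx}+\gamma\Phi_x^2),\qquad \Phi(1,x)=\beta^{-1}\log\cosh\beta x.
\end{equation}
The Parisi measure $\nu$ minimizes $\Phi(0,H)-\frac12\int_0^1q\gamma(q)\dd q$. We call $(\beta,H)$ \emph{broken} if $\nu$ is not a point mass. In that case, by \cite[Theorems 1.1 and B.1]{L},
\[
 \nu=a_-\delta_{q_-}+f(q)\mathbf 1_{(q_-,q_+)}\dd q+a_+\delta_{q_+},\qquad 0\le q_-<q_+<1,
\]
where $f$ is smooth and positive on $[q_-,q_+]$. If $H=0$, then $(\beta,H)$ is broken exactly when $\beta>1$, and $q_-=a_-=0$.

The letter $K$ denotes absolute positive constants, and $A\asymp A'$ means $A'/K\le A\le KA'$. Our first result estimates each part of $\nu$.

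\begin{theorem}\label{thm:uniform}
For every broken $(\beta,H)$ and every $q\in[q_-,q_+]$,
\[
 f(q)\asymp\frac1{\beta(1-q)^{3/2}},\qquad
 a_-\asymp\frac{q_-}{\beta\sqrt{1-q_-}},\qquad
 a_+>\sqrt2-1,\qquad 1\le\beta^2(1-q_+)\le2.
\]
\end{theorem}

The exact asymptotics involve a constant that we now define. For $c\ge0$, let $\sigma_c$ be the unique positive solution of
\begin{equation}\label{eq:ode}
 \sigma''+\frac1\sigma+2c=0\quad\text{on }(-1,1),\qquad \sigma(\pm1)=0.
\end{equation}
Let $c_*$ be the least $c\ge0$ for which
\begin{equation}\label{eq:hardy}
 \int_{-1}^1\frac{\psi^2}{\sigma_c^2}\dd y\le\frac12\int_{-1}^1(\psi')^2\dd y
 \qquad\text{for all }\psi\in H_0^1(-1,1).
\end{equation}
We show in Proposition~\ref{prop:liouville} that $c_*$ exists and is positive.

\begin{theorem}\label{thm:scaling}
\textup{(i)} For every $\epsilon>0$ there is $R<\infty$ such that, if $(\beta,H)$ is broken and $R\beta^{-2}\le1-q\le(1-q_-)/R$, then
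\[
 \bigl|\beta(1-q)^{1/2}\nu([0,q])-c_*\bigr|+\bigl|2\beta(1-q)^{3/2}f(q)-c_*\bigr|<\epsilon.
\]
\textup{(ii)} There are constants $a_*\in[\sqrt2-1,1/2]$ and $\tau_*\in[1,2]$, and a smooth function $m_*$ on $(\tau_*,\infty)$, such that
\[
 a_+\to a_*,\qquad \beta^2(1-q_+)\to\tau_*,\qquad
 \nu([0,1-\tau/\beta^2])\to m_*(\tau)\quad(\tau>\tau_*)
\]
along every broken sequence with $\beta^2(1-q_-)\to\infty$. In particular, these limits hold when $\beta\to\infty$ and $H$ stays bounded.
\end{theorem}

At zero temperature the terminal condition in \eqref{eq:pde} is $|x|$. The same functional is then minimized over nonnegative, nondecreasing, right-continuous, integrable functions $\gamma$ on $[0,1)$ \cite{ACground}. The minimizer $\gamma_\infty$ is unique \cite[Theorem 4]{CHL}.

\begin{theorem}\label{thm:zero}
For every $H\ge0$ there is $q_0\in[0,1)$, positive exactly when $H>0$, such that $\gamma_\infty$ vanishes on $[0,q_0)$ and is smooth on $[q_0,1)$. Moreover,
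\[
 \gamma_\infty(q_0)\asymp\frac{q_0}{\sqrt{1-q_0}},\qquad
 \gamma_\infty'(q)\asymp(1-q)^{-3/2}\quad(q_0\le q<1),
\]
and
\[
 \lim_{q\uparrow1}(1-q)^{1/2}\gamma_\infty(q)=\lim_{q\uparrow1}2(1-q)^{3/2}\gamma_\infty'(q)=c_*.
\]
\end{theorem}

The proofs are completed in Section~\ref{sec:proofs}. Theorem~\ref{thm:scaling} and the limits in Theorem~\ref{thm:zero} are new even at zero field. Strict monotonicity of $\gamma_\infty$ on $[q_0,1)$ is the absence of an overlap gap assumed by Sellke \cite{Sellke} for optimization in a field.

Numerically, $c_*^2\approx0.4108$, $\tau_*\approx1.59$, and $a_*\approx0.45$ \cite{Pankov,CR}; we neither use nor verify these values. We do not determine the optimal uniform lower bound for $a_+$. Our results place it in $[\sqrt2-1,a_*]$, and we expect it to equal $a_*$.

\subsection{Ideas of the proof}

Write $\tau=1-q$, $B=\Phi_x$, and $C=\Phi_{xx}$, and let $p$ be the symmetrized density of the Parisi diffusion. On the support, $\int p(1-B^2)\dd x=\tau$ and $\int pC^2\dd x=1$.

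\medskip
\emph{Step 1: Compare the density with the drift.}
We show that $p_x/p\le\gamma B$ for $x\ge0$, in every field. Together with the two constraints, this fixes the spatial scale of $C$ at $\sqrt\tau$. The moment inequality of \cite{L} then gives Theorem~\ref{thm:uniform}.

\medskip
\emph{Step 2: Blow up at $q=1$.}
The equations and both constraints are invariant under parabolic rescaling. The uniform bounds give limits defined for all $\tau>0$, and it remains to classify them. This scheme is familiar from the study of singularities of parabolic equations \cite{GK}.

\medskip
\emph{Step 3: Measure the failure of self-similarity.}
We use the magnetization $y=B$ as the spatial coordinate, as in the Legendre-transformed Parisi PDE of \cite{CPS,JSS}. A potential $\Pi$ of the density and the function $\tau\Pi_\tau$ have the same mass, and they coincide for a self-similar solution. We study their relative entropy $\cE$, in the spirit of \cite{MMP}. In the time $r=\log\tau$ it satisfies
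\[
 \cE_r\ge\delta_0\cE+2\cD,\qquad \cD_r\ge-\tfrac32\cD,
\]
for an auxiliary quantity $\cD$ and some $\delta_0>0$. The first inequality rests on a Hardy inequality. The second expresses convexity of the Parisi functional in the direction of rescaling. Solutions that are bounded on the whole line must vanish, which proves self-similarity.

\medskip
\emph{Step 4: Compare two limits at the thermal scale.}
Limits at the scale $1-q\asymp\beta^{-2}$ are not self-similar, but Step 3 shows that they approach the self-similar solution at a definite rate. This rate suffices for a uniqueness argument of the type used for mean field games \cite{LL}.

\section{Estimates for the Parisi PDE}

This section collects the results of \cite{L} that we use. Fix $\beta<\infty$, let $\gamma$ correspond to the Parisi measure, and let
\[
 \dd X_q=\gamma(q)B(q,X_q)\dd q+\dd W_q,\qquad X_0=H.
\]
The objects of \cite{L} are $U(t,x)=\beta\Phi(t/\beta^2,x/\beta)$ and $Y_t=\beta X_{t/\beta^2}$. Inside expectations, functions are evaluated at $(q,X_q)$. Let $p(q,\cdot)$ be the even part of the density of $X_q$, and put
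\[
 \ell=\frac{p_x}p,\qquad \zeta=-\frac{C_x}{2C},\qquad k=\zeta_x,\qquad
 c_0=C(q,0),\qquad \lambda^2=k(q,0).
\]
In statements about $[q_-,q_+]$, the value of $\gamma$ at $q_+$ is its left limit.

\begin{proposition}[\cite{L}]\label{prop:input}\leavevmode
\begin{enumerate}
\item[(a)] The function $B$ is odd, $B(q,\infty)=1$, and $0<C\le\beta(1-B^2)$. For fixed $\beta$, each ratio $\partial_x^jC/C$ is bounded. For $q\ge q_+$ one has $B=\tanh\beta x$. On $x>0$, the function $k/C$ is nondecreasing, $\zeta/x$ is nonincreasing, and
\[
 \gamma C\le k\le\lambda^2,\qquad
 \lambda\tanh\lambda x\le\zeta\le\min\{\lambda^2x,\beta\},\qquad
 \zeta^2\ge\lambda^2(1-C/c_0).
\]
\item[(b)] Put $F=\E C_x^2$, $G=\E C^3$, and $J=\E[C_{xx}^2-12\gamma CC_x^2+6\gamma^2C^4]$. Then $(\E B^2)'=\E C^2$ and $(\E C^2)'=F-2\gamma G$. The derivative of the expectation of any monomial of degree at least two in $C,C_x,\dots$ is a combination of such expectations, with coefficients affine in $\gamma$. If $H>0$, then $\E B^2=q$ and $\E C^2\le1$ on the support.
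\end{enumerate}
If $(\beta,H)$ is broken and $q\in[q_-,q_+]$, the following also hold.
\begin{enumerate}
\item[(c)] $\E B^2=q$, $\E C^2=1$, $\gamma=F/(2G)$, and $\gamma'=J/(2G)$.
\item[(d)] If $H>0$, then $\alpha=H/(\lambda q)$ and $d=1/(\lambda^2q)$ satisfy $\alpha^2<\kappa$ and $d>\alpha^4/\kappa$, where $\kappa=169/625$. If $H=0$ and $q>0$, then $pe^{-\gamma\Phi}$ is nonincreasing on $x\ge0$.
\item[(e)] $J\ge\lambda^4/K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is \cite[Lemmas 3.1--3.4]{L}, and (b) is \cite[Lemmas 2.1--2.2]{L}. Part (c) is in \cite[Section 8 and Appendix B]{L}, and (d) is \cite[Proposition 5.3 and Lemma 4.1]{L}.

Part (e) is read off from \cite[Sections 6--7]{L}, which also apply at $H=0$ by \cite[Appendix B]{L}. Put $\mu=\gamma c_0/\lambda^2$. There $J=2\lambda^4\mathsf M^2\mathsf O$ with $\mathsf M\ge2\mu/3$, and $\mu<29/40$ by Proposition 7.2. For $\mu\le11/20$, the proof of Proposition 7.1 gives, with $t=(1-\mu)/\mu\ge9/11$,
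\[
 \mathsf O\ge\frac{26195840t^2+37004946t-42207909}{68310000}>\frac2{25}.
\]
Hence $\mu^2\mathsf O\ge1/K$ in this range. For $11/20\le\mu\le29/40$, Lemmas 7.3 and 7.5 and the proof of Proposition 7.6 bound $\mathsf O$ below by a fixed positive continuous function on a compact set. The point $q=0$ follows by continuity.
\end{proof}

Integrating the bounds in (a) and using $\int_0^\infty C\dd x=1$ gives, for $x\ge0$,
\begin{equation}\label{eq:basic}
 c_0e^{-\lambda^2x^2}\le C\le c_0\sech^2\lambda x,\qquad
 \gamma\le\lambda\le c_0\le2\lambda,\qquad \gamma B\le\zeta.
\end{equation}

\begin{lemma}\label{lem:concave}
For every $q$, one has $c_0(1-B^2)\le C$, $c_0-C\le B\zeta$, and $C^2\le2\lambda^2(1-B^2)$.
\end{lemma}

\begin{proof}
Write $C=\Sigma(y)$ with $y=B$. Then $\Sigma(\pm1)=0$, $\Sigma_y=-2\zeta$, and $\Sigma_{yy}=-2k/C$. Since $k/C$ is nondecreasing, $\Sigma_y/y$ is nonincreasing on $(0,1)$. Thus $\Sigma$ is a concave function of $y^2$, and its chord and tangent inequalities are the first two claims. The third follows from $(\Sigma^2)_{yy}\ge-4\lambda^2$.
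\end{proof}

In the reverse time $\tau=1-q$, the equations and constraints read
\begin{gather}
 B_\tau=\tfrac12B_{xx}+\gamma BB_x,\qquad p_\tau=-\tfrac12p_{xx}+\gamma(Bp)_x,\label{eq:system}\\
 \int p(1-B^2)\dd x=\tau,\qquad \int pC^2\dd x=1,\label{eq:constraints}
\end{gather}
where \eqref{eq:constraints} holds on the support. For $\theta>0$, these relations are preserved by
\begin{equation}\label{eq:rescale}
 (\gamma,B,p)\longmapsto\bigl(\sqrt\theta\,\gamma(\theta\tau),\ B(\theta\tau,\sqrt\theta x),\ \theta^{-1/2}p(\theta\tau,\sqrt\theta x)\bigr),
\end{equation}
which replaces $\beta$ by $\beta\sqrt\theta$.

\section{The diffusion density and uniform bounds}

Throughout this section $(\beta,H)$ is broken. We bound the slope of $\log p$ and deduce that $\sqrt\tau$ is the only spatial scale on the support. Let $\rho$ be the probability measure with density proportional to $pC^2$. For odd $\phi$ of polynomial growth, integration by parts gives
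\begin{equation}\label{eq:ibp}
 \E_\rho\phi_x=\E_\rho[\phi(4\zeta-\ell)].
\end{equation}

\begin{lemma}\label{lem:slope}
For $q\in[q_-,1]$, $q>0$, and $x\ge0$, one has $-x/q\le\ell\le\gamma B$. In particular, $p\sqrt C$ is nonincreasing on $x\ge0$.
\end{lemma}

\begin{proof}
\emph{Step 1: The upper bound at $q_-$ when $H>0$.}
Here $X_{q_-}$ is Gaussian. Put $v=\lambda x$, $A=C/c_0$, $u=\zeta/\lambda$, and $\mu=\gamma c_0/\lambda^2\le1$. Then $\ell/\lambda=\alpha\tanh\alpha v-dv$, and we must prove
\begin{equation}\label{eq:target}
 \alpha\tanh\alpha v-dv\le\mu\int_0^vA.
\end{equation}
Proposition~\ref{prop:input} gives $u'\ge A$, $u^2\ge1-A$, and $u\ge\tanh v$. The identity $F=2\gamma G$ becomes
\begin{equation}\label{eq:mu}
 \mu\E_\rho A=2\E_\rho u^2,\qquad\text{so that}\qquad \E_\rho A\ge\frac2{2+\mu}.
\end{equation}
The inequality \eqref{eq:target} is clear if $d\ge\alpha^2$, so assume $d<\alpha^2<\kappa$. Since $\ell/\lambda\le u$ for $v\ge0$, \eqref{eq:ibp} with $\phi=v$ gives $\E_\rho[uv]\le1/3$. With $\phi=u$ it gives
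\[
 \E_\rho A\le\E_\rho u'\le4\E_\rho u^2+d\,\E_\rho[uv]\le2\mu\E_\rho A+\kappa/3.
\]
If $\mu\le1/2$, then $1-2\mu\le5\kappa/12$ by \eqref{eq:mu}. In either case $\mu>0.44$. Since $A\ge e^{-v^2}$, the right side of \eqref{eq:target} is at least $0.29\min\{v,1\}$. The left side is at most $(\alpha^2-\alpha^4/\kappa)v\le\kappa v/4$, which suffices for $v\le4$. For $v\ge4$ it is at most $\alpha-4\alpha^4/\kappa\le\frac34(\kappa/16)^{1/3}<0.2$.

\medskip
\emph{Step 2: Propagation.}
The upper bound says that $g=pe^{-\gamma\Phi}$ is nonincreasing on $x\ge0$. On $(q_-,q_+)$ one has $g_q=\frac12g_{xx}-\gamma'\Phi g$, and therefore
\[
 (g_x)_q=\tfrac12(g_x)_{xx}-\gamma'\Phi g_x-\gamma'Bg,\qquad g_x(q,0)=0.
\]
Since $\gamma',\Phi\ge0$, the maximum principle preserves $g_x\le0$. For $H=0$, use Proposition~\ref{prop:input}(d) instead. At $q_+$ the function $g$ is multiplied by the decreasing factor $e^{-\beta a_+\Phi}$, and afterwards it solves the heat equation. This proves the upper bound. The last claim follows from $\gamma B\le\zeta$.

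\medskip
\emph{Step 3: The lower bound.}
Put $b=\gamma B$ and $Z=p_x+xp/q$. The forward equation gives, on $x\ge0$,
\[
 Z_q-\tfrac12Z_{xx}+bZ_x+(2b_x+1/q)Z=p\bigl((xb)_x/q-b_{xx}\bigr)\ge0,\qquad Z(q,0)=0.
\]
If $H>0$, then $Z\ge0$ at $q_-$, and the maximum principle applies. If $H=0$, remove the drift on $[0,\delta]$, so that $Z=0$ at time $\delta$. The resulting monotonicity of $pe^{x^2/(2q)}$ persists as $\delta\downarrow0$.
\end{proof}

\begin{lemma}\label{lem:scale}
On $[q_-,q_+]$,
\begin{equation}\label{eq:scale}
 \frac1{2\tau}\le\lambda^2\le c_0^2\le\frac2\tau,\qquad \frac{c_0}2\le G\le c_0.
\end{equation}
Moreover, $1\le\beta^2(1-q_+)\le2$. For $q\ge q_+$, one has $\E C^2\le1$ and $\E(1-B^2)\ge\tau$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:concave} gives $1=\E C^2\le2\lambda^2\tau$. Next, integrate $(pCB)_x$ and use $\ell\le\zeta$ on $x\ge0$:
\[
 1=\E C^2=\E[CB(2\zeta-\ell)]\ge\E[CB\zeta]\ge c_0\E C-1.
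\]
Thus $\E C\le2/c_0$, and $\tau=\E(1-B^2)\le\E C/c_0\le2/c_0^2$. The Cauchy--Schwarz inequality gives $G\ge1/\E C\ge c_0/2$, and $G\le c_0$ is clear. At $q_+$ one has $c_0=\beta$ and $1=\beta^2\E(1-B^2)^2\le\beta^2\tau$.

For $q>q_+$, one has $\zeta=\beta B$ and $C=\beta(1-B^2)$. Hence \eqref{eq:ibp} with $\phi=B$ gives $\E_\rho(1-B^2)\ge3\E_\rho B^2$. It follows that
\[
 (\E C^2)'=\beta^2\,\E C^2\cdot\E_\rho[4B^2-2(1-B^2)]\le0.
\]
So $\E C^2\le1$, and integration gives $\E B^2\le q$.
\end{proof}

\begin{lemma}\label{lem:derivatives}
There are constants $K_j$, depending only on $j\ge0$, such that
\begin{equation}\label{eq:ratios}
 |\partial_x^jC|\le K_j\tau^{-j/2}\bigl(1+|x|/\sqrt\tau\bigr)^jC\qquad(q_-\le q<1).
\end{equation}
On $[q_-,q_+]$, one has $|\gamma^{(j)}|\le K_j\tau^{-j-1/2}$ and $\gamma'\asymp\tau^{-3/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:basic} and Lemma~\ref{lem:scale}, the quantities $\gamma,\lambda,c_0$ are at most $\sqrt{2/\tau}$ on $[q_-,1)$. Rescale by \eqref{eq:rescale} so that the time under consideration is $\tau=1$. Since $|B|\le1$ and $\gamma\le2$ on $[1/2,1]$, Duhamel's formula bounds every spatial derivative of $B$ on $[3/4,1]$. Thus
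\[
 C_\tau=\tfrac12C_{xx}+(\gamma B)C_x+(\gamma C)C
\]
is a linear equation whose coefficients have bounded spatial derivatives. The bounds on $\zeta$ and $k$ give $|\partial_x\log C|\le K(1+|x|)$ and $|\partial_\tau\log C|\le K(1+|x|)^2$. Hence $C$ varies by a bounded factor on the parabolic cylinder of radius $(2+|x|)^{-1}$ ending at $(1,x)$. Interior estimates on this cylinder give \eqref{eq:ratios}.

By Proposition~\ref{prop:input}(b,c), $\gamma^{(j)}$ is a polynomial in $1/G$ and in expectations of monomials of degree at least two. At $\tau=1$, \eqref{eq:ratios} bounds each such expectation by a multiple of a moment of $1+|x|$ under $\rho$. The density of $\rho$ is $C^{3/2}$ times a nonincreasing function of $|x|$, so these moments are bounded by \eqref{eq:basic}. This proves the upper bounds. Finally, $\gamma'=J/(2G)\ge\lambda^4/(Kc_0)$.
\end{proof}

\section{Blow-up limits}

We now extract the limits to be classified. Consider broken parameters $(\beta_n,H_n)$ and scales $\theta_n>0$ with $\theta_n/(1-q_{-,n})\to0$. Put $b_n=\beta_n\sqrt{\theta_n}$. We say that the sequence has \emph{type $1$} if $b_n=1$ for all $n$, and \emph{type $\infty$} if $b_n\to\infty$. Let $(\gamma_n,B_n,p_n)$ be the solutions rescaled by \eqref{eq:rescale}, and put $\tau_{+,n}=(1-q_{+,n})/\theta_n$. From now on time is $\tau$, so $\gamma$ is nonincreasing.

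\begin{lemma}\label{lem:limit}
Along a subsequence, $\tau_{+,n}\to\tau_+$, with $\tau_+\in[1,2]$ in type $1$ and $\tau_+=0$ in type $\infty$. The functions $B_n,p_n$ and their spatial derivatives converge locally uniformly on $(0,\infty)\times\R$, and $\gamma_n$ converges in $C^\infty_{\rm loc}(\tau_+,\infty)$. The limit $(\gamma,B,p)$ has the following properties.
\begin{enumerate}
\item[(a)] It solves \eqref{eq:system} and satisfies Proposition~\ref{prop:input}\textup{(a)}, Lemma~\ref{lem:concave}, and \eqref{eq:ratios}. Here $\beta=1$ in type $1$, and the statements involving $\beta$ are omitted in type $\infty$. In type $1$, $\gamma=1$ on $(0,\tau_+)$.
\item[(b)] For $\tau\ge\tau_+$, the constraints \eqref{eq:constraints} and the bounds \eqref{eq:scale} hold, and $p(\tau,0)\asymp\sqrt\tau$. For $\tau<\tau_+$, one has $\int p(1-B^2)\dd x\ge\tau$.
\item[(c)] $0\le\ell\le\gamma B\le\zeta$ for $x\ge0$.
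\item[(d)] In type $\infty$, $2\zeta-\gamma B\ge x/\tau$ for $x\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:scale} and~\ref{lem:derivatives} give compactness of $\tau_{+,n}$, $\gamma_n$, and $B_n$. Lemma~\ref{lem:slope} becomes
\[
 -\frac{\theta_nx}{1-\theta_n\tau}\le\ell_n\le\gamma_nB_n\le\zeta_n\qquad(x\ge0),
\]
and $\theta_n\to0$. With $\int p_nC_n^2\le1$ and \eqref{eq:basic}, the lower bound gives a locally uniform upper bound for $p_n(\tau,0)$. The upper bound gives $p_n\le p_n(\tau,0)(c_0/C_n)^{1/2}$. When $\int p_nC_n^2=1$, the two bounds yield $p_n(\tau,0)\asymp\sqrt\tau$ for large $n$. Interior estimates now give compactness of $p_n$. The integrands in \eqref{eq:constraints} are dominated by multiples of $\sqrt{C_n}$, so the integrals converge. This proves (a)--(c).

For (d), fix $n$ and put $\Psi=2\zeta_n-\gamma_nB_n$. On the rescaled support, differentiating \eqref{eq:system} gives
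\[
 \Psi_\tau-\tfrac12\Psi_{xx}+\Psi\Psi_x=2\gamma_nC_n\zeta_n-\gamma_n'B_n\ge0\qquad(x\ge0).
\]
Also $\Psi(\tau,0)=0$ and $\Psi(\tau_{+,n},x)\ge b_n\tanh b_nx$. Let $\mathsf P_t$ be the heat semigroup. Comparison with the Cole--Hopf solution of Burgers' equation gives
\[
 \Psi(\tau,x)\ge-\partial_x\log\mathsf P_{\tau-\tau_{+,n}}[\sech(b_n\,\cdot)](x).
\]
When $b_n\to\infty$, the right side converges to $x/\tau$.
\end{proof}

For a limit, use $y=B(\tau,x)\in(-1,1)$ as the spatial coordinate, and define
\[
 \Sigma=C,\qquad w=pC,\qquad M=\int_0^xp,\qquad \Pi=2\int_{|x|}^\infty CM .
\]
Then $\Pi$ is even, vanishes at $y=\pm1$, and satisfies $\Pi_y=-2M$ and $\Pi_{yy}=-2p/\Sigma$. At fixed $y$,
\[
 M_\tau=-\tfrac12p_x+\gamma Bp-pB_\tau/C=-\tfrac12w_y.
\]
Thus \eqref{eq:system} becomes
\begin{equation}\label{eq:ysystem}
 (1/\Sigma)_\tau=-\tfrac12\Sigma_{yy}-\gamma,\qquad \Pi_\tau=w=-\tfrac12\Sigma^2\Pi_{yy}.
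\end{equation}
Integrating by parts also gives $\int\Pi\dd y=\int p(1-B^2)\dd x$ and $\int w\dd y=\int pC^2\dd x$.

\section{The entropy inequality}\label{sec:entropy}

This section contains the main estimate. Fix a limit of either type, and let $\tau=e^r>\tau_+$. We pass to self-similar variables by setting
\[
 m=\sqrt\tau\,\gamma,\qquad \sigma=\sqrt\tau\,\Sigma,\qquad \varpi=\Pi/\tau,\qquad \Omega=w/\varpi.
\]
The symbols $x,C,p,M,\zeta,k,\ell$ now refer to the solution rescaled by \eqref{eq:rescale} with $\theta=\tau$, at time one. Thus $\dd y=\sigma\dd x$ and
\begin{equation}\label{eq:unit}
 m\le\sqrt2,\qquad \tfrac12\le\lambda^2\le c_0^2\le2,\qquad p(0)\asymp1,\qquad
 \int\varpi\dd y=\int w\dd y=1.
\end{equation}
Put $\xi=k-m\sigma-\frac12$, which lies in $[-\frac12,\frac32]$. Since $k=-\frac12\sigma\sigma_{yy}$, \eqref{eq:ysystem} gives, at fixed $y$,
\begin{equation}\label{eq:ss}
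 \sigma_r=-\xi\sigma,\qquad \varpi_r=w-\varpi,\qquad w=-\tfrac12\sigma^2\varpi_{yy}.
\end{equation}
With $\varphi(t)=t\log t-t+1\ge0$, define
\[
 \cE=\int\varphi(\Omega)\varpi\dd x,\quad
 \cI=\int\frac{\Omega_x^2}\Omega\varpi\dd x,\quad
 \cD=\int\xi(1-\Omega)\varpi\dd x,\quad
 \cV=\int\xi^2\Omega\varpi\dd x.
\]

\subsection{Comparison of the entropy with its dissipation}

We first describe the weight $\varpi$ through $\eta=-\varpi_x/\varpi=2CM/\varpi$.

\begin{lemma}\label{lem:shape}
For $x>0$, the following hold.
\begin{enumerate}
\item[(a)] $\eta\le2\zeta$ and $\eta/(2x)\le\Omega\le2+\eta\le2+4x$.
\item[(b)] $\eta(x)\ge\zeta(R)-1/R$ for $x\ge R$. In type $\infty$, $\eta(x)\ge x$.
\item[(c)] Both $C(1+\sqrt\Omega)$ and $C(1+\sqrt\Omega)/\eta$ are nonincreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $M/x=\int_0^1p(tx)\dd t$, Lemma~\ref{lem:limit}(c) gives $0\le(\log(M/x))_x\le mB$. Equivalently, $1/x\le p/M\le1/x+mB$. Hence $N=CM/x$ satisfies
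\[
 \zeta\le2\zeta-mB\le-N_x/N\le2\zeta,\qquad \varpi(x)=2\int_x^\infty tN(t)\dd t.
\]
As $\zeta(t)/t$ is nonincreasing, $N(t)\ge N(x)e^{-\zeta(x)(t^2-x^2)/x}$ for $t\ge x$. Integration gives $\varpi\ge xN/\zeta$, that is, $\eta\le2\zeta$. The bounds for $\Omega=\eta p/(2M)$ follow from this, $\zeta\le2x$, and $m\le\sqrt2$.

In type $\infty$, one has $N(t)\le N(x)e^{-(t^2-x^2)/2}$, which gives $\eta\ge x$. In either type, $-(\log CM)_x\ge\zeta(R)-1/R$ on $[R,\infty)$. This proves (b).

Finally, $(\log\Omega)_x=\ell-2\zeta+\eta\le\zeta$, so $C\sqrt\Omega$ is nonincreasing. The second function in (c) equals $(\varpi+\sqrt{w\varpi})/(2M)$. Here $\varpi$ and $w$ decrease, while $M$ increases.
\end{proof}

Since $p\le KC^{-1/2}$, we have $\varpi\le K(1+|x|)\sqrt C\le Ke^{-|x|/2}$. With Lemma~\ref{lem:shape}(a), this shows that $\cE$ and $\cD$ are bounded uniformly in $r$. The remaining estimates use the condition
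\begin{equation}\label{eq:H}
 \eta(x)\ge\tfrac79\min\{x,3\}\qquad(x>0),
\end{equation}
which always holds in type $\infty$.

\begin{lemma}\label{lem:hardy}
If \eqref{eq:H} holds, then $\cI\ge\frac{51}{50}\cE$.
\end{lemma}

\begin{proof}
By symmetry we work on $x>0$. Put $\omega=\sqrt\Omega$ and $V(x)=\int_0^x|\omega_x|$.

\medskip
\emph{Step 1: Using the mass constraint.}
We claim that
\begin{equation}\label{eq:anchor}
 \int(\omega-1)^2\varpi\le\int V^2\varpi,\qquad
 \int(\omega-1)^2\eta\varpi\le\int V^2\eta\varpi.
\end{equation}
Let $\mathsf a$ be the probability measure with density proportional to $C(1+\omega)\varpi$. Let $\mathsf b$ have density proportional to $\varpi$ or to $\eta\varpi$. By Lemma~\ref{lem:shape}(c), their tail functions satisfy $\bar{\mathsf a}\le\bar{\mathsf b}$. The last identity in \eqref{eq:unit} says that $\int(\omega-1)\dd\mathsf a=0$. Therefore
\[
 \omega(x)-1=\int_0^\infty\bigl(\mathbf 1_{s<x}-\bar{\mathsf a}(s)\bigr)\omega_x(s)\dd s.
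\]
For $s\le t$,
\[
 \int\bigl(\mathbf 1_{s<x}-\bar{\mathsf a}(s)\bigr)\bigl(\mathbf 1_{t<x}-\bar{\mathsf a}(t)\bigr)\mathsf b(\mathrm dx)
 =\bar{\mathsf b}(t)\bigl(1-\bar{\mathsf a}(s)\bigr)-\bar{\mathsf a}(t)\bigl(\bar{\mathsf b}(s)-\bar{\mathsf a}(s)\bigr),
\]
and this number lies in $[0,\bar{\mathsf b}(t)]$. Since $\int V^2\dd\mathsf b=\iint|\omega_x(s)||\omega_x(t)|\bar{\mathsf b}(s\vee t)\dd s\dd t$, we obtain \eqref{eq:anchor}.

\medskip
\emph{Step 2: Hardy's inequality.}
Put $\chi=\sinh(x/3)$. Expanding $\int(V_x-V\chi_x/\chi)^2\varpi\ge0$ and using $V(0)=0$ gives
\[
 \int V_x^2\varpi\ge\int\Bigl(\frac\eta3\coth\frac x3-\frac19\Bigr)V^2\varpi\ge\frac23\int V^2\varpi,
\]
where the last step uses \eqref{eq:H}. Consequently $\int V^2\eta\varpi=2\int VV_x\varpi\le\sqrt6\int V_x^2\varpi$.

\medskip
\emph{Step 3: Conclusion.}
The function $t\mapsto\varphi(t^2)$ vanishes to second order at $1$, and its second derivative is $4+4\log t\le4t$. Taylor's formula and Lemma~\ref{lem:shape}(a) give
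\[
 \varphi(\Omega)\le\bigl(\tfrac43+\tfrac23\omega\bigr)(\omega-1)^2
 \le\bigl(2+\tfrac16\Omega\bigr)(\omega-1)^2\le\bigl(\tfrac73+\tfrac16\eta\bigr)(\omega-1)^2.
\]
Since $4V_x^2=\Omega_x^2/\Omega$, Steps 1 and 2 yield $\cE\le\frac14\bigl(\frac72+\frac{\sqrt6}6\bigr)\cI\le\frac{50}{51}\cI$.
\end{proof}

\subsection{Evolution of the entropy}

\begin{lemma}\label{lem:identities}
On any interval of times $r$ where \eqref{eq:H} holds,
\begin{equation}\label{eq:identities}
 \cD_r=-\tfrac32\cD+2\cV,\qquad
 \cE_r=\tfrac12(\cI-\cE)+m\int\varphi(\Omega)\varpi\dd y+2\cD.
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi=\varpi-w$ and $z=\xi/\sigma=-\frac12\sigma_{yy}-\frac1{2\sigma}-m$, so that $\cD=\int z\psi\dd y$. From \eqref{eq:ss}, $(1/\sigma)_r=z$ and
\begin{gather*}
 \varpi_r=-\varpi-\tfrac12\sigma^2\varpi_{yy},\qquad
 w_r=-w-\tfrac12\sigma^2w_{yy}-2\xi w,\\
 \psi_r=-\psi-\tfrac12\sigma^2\psi_{yy}+2\xi w,\qquad
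 z_r=\tfrac12(\sigma^2z)_{yy}-\tfrac12z-m_r.
\end{gather*}
In $\cD_r$ the second-order terms cancel after integration by parts. The term $m_r$ disappears because $\int\psi\dd y=0$. This proves the first identity.

Next put $\mathfrak e=\varpi\varphi(\Omega)=w\log\Omega+\psi$, so that $\cE=\int\mathfrak e\,\sigma^{-1}\dd y$. The chain rule gives
\[
 \mathfrak e_r=w_r\log\Omega+(1-\Omega)\varpi_r,\qquad
 \mathfrak e_{yy}=w_{yy}\log\Omega+(1-\Omega)\varpi_{yy}+\varpi\Omega_y^2/\Omega.
\]
Hence
\[
 \mathfrak e_r=-\mathfrak e-\tfrac12\sigma^2\mathfrak e_{yy}+\tfrac12\sigma^2\varpi\Omega_y^2/\Omega-2\xi(\mathfrak e-\psi).
\]
Using $-\frac12\int\sigma\mathfrak e_{yy}\dd y=\int k\mathfrak e\,\sigma^{-1}\dd y$, we find
\[
 \cE_r=\int\Bigl(\frac{\mathfrak e_r}\sigma+z\mathfrak e\Bigr)\dd y
 =\int(k-\xi-1)\frac{\mathfrak e}\sigma\dd y+\tfrac12\cI+2\cD.
\]
Since $k-\xi-1=m\sigma-\frac12$, this is the second identity.

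To justify these calculations, integrate over $|y|\le1-\delta$ and a compact time interval, and let $\delta\downarrow0$. Interior estimates on the cylinders of Lemma~\ref{lem:derivatives} bound each spatial derivative of $p$ by a polynomial in $|x|$ times $C^{-1/2}$. By \eqref{eq:ratios}, \eqref{eq:H}, and Lemma~\ref{lem:shape}, the functions $\log\Omega$, $\Omega_x/\Omega$, and all derivatives of $\zeta$ grow at most polynomially. Thus every boundary term, and every integrand written with respect to $\dd x$, is bounded by a polynomial times $\sqrt C$. This bound decays exponentially, locally uniformly in $r$.
\end{proof}

\begin{proposition}\label{prop:decay}
Suppose that \eqref{eq:H} holds for all $r\ge r_0$. Then, on $[r_0,\infty)$, one has $\cD\le0$ and $\cE\le\frac43|\cD|$. Moreover, $e^{(3/2+\delta)r}|\cD|$ is nonincreasing there, for an absolute constant $\delta>0$.
\end{proposition}

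\begin{proof}
By Lemmas~\ref{lem:hardy} and~\ref{lem:identities}, $e^{3r/2}\cD$ is nondecreasing and
\begin{equation}\label{eq:growth}
 \cE_r\ge\delta_0\cE+2\cD,\qquad \delta_0=1/100.
\end{equation}
If $\cD$ were positive at some time, it would remain positive, and \eqref{eq:growth} would make $\cE$ unbounded. Thus $\cD\le0$, and $e^{3r/2}|\cD|$ is nonincreasing. Integrating \eqref{eq:growth} and using boundedness of $\cE$ gives
\begin{equation}\label{eq:ED}
 \cE(r)\le2\int_r^\infty e^{-\delta_0(s-r)}|\cD(s)|\dd s\le\frac{2|\cD(r)|}{3/2+\delta_0}.
\end{equation}

There is an absolute constant $\Lambda$ such that
\[
 -2\xi(1-\Omega)\le\tfrac32\varphi(\Omega)+\Lambda\xi^2\Omega\qquad(\xi\ge-\tfrac12,\ \Omega>0).
\]
Indeed, fix $\Omega_0\in(0,1)$ with $\varphi(\Omega_0)=2/3$. For $\Omega\le\Omega_0$, the left side is at most $1\le\frac32\varphi(\Omega)$. For $\Omega\ge\Omega_0$, it is at most $\Lambda\xi^2\Omega+(1-\Omega)^2/(\Lambda\Omega)$, and $(1-\Omega)^2/\Omega\le K\varphi(\Omega)$.

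Integration gives $2|\cD|\le\frac32\cE+\Lambda\cV$. By \eqref{eq:ED}, $\frac32\cE$ is at most a fixed proper fraction of $2|\cD|$. Hence $2\cV\ge\delta|\cD|$ for an absolute $\delta>0$, and \eqref{eq:identities} gives $|\cD|_r\le-(\frac32+\delta)|\cD|$.
\end{proof}

\section{Classification of the limits}

We show that there is exactly one limit of each type. Sequences of both types exist, for example with $H_n=0$ and $\beta_n\to\infty$.

\subsection{The self-similar limit}

\begin{proposition}\label{prop:liouville}
The constant $c_*$ is well defined and positive. There is a unique limit of type $\infty$. It is self-similar, with $\gamma(\tau)=c_*/\sqrt\tau$, $\sigma=\sigma_{c_*}$, and a time-independent profile $\varpi=\varpi_*$.
\end{proposition}

\begin{proof}
We first treat \eqref{eq:ode}. The even solution with $\sigma(0)=s$ reaches zero at
\[
 y=\int_0^1\frac{s\dd t}{\sqrt{2\log(1/t)+4cs(1-t)}},
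\]
which increases from $0$ to $\infty$ with $s$. Thus a solution exists. If $c\le c'$, then any two corresponding solutions satisfy
\[
 (\sigma_c-\sigma_{c'})''=1/\sigma_{c'}-1/\sigma_c+2(c'-c).
\]
The right side would be positive at a positive maximum of $\sigma_c-\sigma_{c'}$, and also at an interior zero maximum if $c<c'$. This proves uniqueness, and shows that $\sigma_c<\sigma_{c'}$ on $(-1,1)$ when $c<c'$.

Now take a limit of type $\infty$. Proposition~\ref{prop:decay} applies on the whole line. Since $\cD$ is bounded, the nonincreasing function $e^{(3/2+\delta)r}|\cD|$ tends to zero as $r\to-\infty$. Hence $\cD\equiv0$, and then $\cE\equiv0$ and $\cV\equiv0$. Thus $\Omega\equiv1$ and $\xi\equiv0$. By \eqref{eq:ss}, $\sigma$ and $\varpi$ do not depend on $r$. The equation $\xi=0$ shows that $m$ is constant and $\sigma=\sigma_m$. The constant $m$ is positive because $\gamma'\ne0$ by Lemma~\ref{lem:derivatives}. Also,
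\begin{equation}\label{eq:eigen}
 \tfrac12\sigma_m^2\varpi''+\varpi=0.
\end{equation}

For $\psi\in C_c^\infty(-1,1)$, \eqref{eq:eigen} gives
\[
 \int(\psi')^2-2\int\psi^2/\sigma_m^2=\int\varpi^2\bigl((\psi/\varpi)'\bigr)^2\ge0.
\]
So \eqref{eq:hardy} holds for $c=m$. Lemma~\ref{lem:limit}(c,d) gives $C\le Ke^{-x^2/2}$ and $p\le Ke^{\sqrt2|x|}$. Therefore $\int(\varpi')^2\dd y=4\int M^2C\dd x<\infty$, and $\varpi\varpi'\to0$ at $\pm1$. Thus $\varpi\in H_0^1$ gives equality in \eqref{eq:hardy} for $c=m$. For $c<m$, the inequality $\sigma_c<\sigma_m$ shows that $\varpi$ violates \eqref{eq:hardy}. Hence $m=c_*$.

Finally, \eqref{eq:eigen} has only one even solution with integral one, and $(\sigma,\varpi)$ determines $(B,p)$.
\end{proof}

\subsection{The limit at the thermal scale}

In this subsection $K'$ denotes constants that may depend on the limits considered. Put $\|\psi\|^2=\int_{-1}^1\psi^2(1-y^2)^{-2}\dd y$.

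\begin{lemma}\label{lem:rate}
Every limit of type $1$ satisfies $\|\varpi-\varpi_*\|\le K'\tau^{-3/4}$ for all large $\tau$.
\end{lemma}

\begin{proof}
Rescale the limit by \eqref{eq:rescale} with factors $R_j\to\infty$. For $n_j$ increasing quickly enough, these rescalings are asymptotic to those of the original solutions at the scales $R_j\theta_{n_j}$, which form a sequence of type $\infty$. By Proposition~\ref{prop:liouville}, the profiles in self-similar variables therefore converge to the self-similar ones as $r\to\infty$, locally uniformly in $x$ with all derivatives.

The limiting profile has $\eta\ge x$ and $\zeta\ge x/2$. Thus, for large $r$, \eqref{eq:H} holds on $(0,10]$ by convergence and on $[10,\infty)$ by Lemma~\ref{lem:shape}(b). The same lemma shows that, for each $a$, the integral $\int e^{a|x|}\varpi\dd x$ is bounded for large $r$. Proposition~\ref{prop:decay} gives $\cE\le K'\tau^{-3/2-\delta}$.

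For $x\ge0$, integrating $C$ over $[x,x+(1+x)^{-1}]$ and using $\zeta\le2x$ gives $C\le K(1+x)(1-B)$. We also have $M\le Kxe^{\sqrt2x}$ and $(\Omega-1)^2\le2\max\{1,\Omega\}\varphi(\Omega)$. Since $\varpi_r=(\Omega-1)\varpi$ and $\varpi=2CM/\eta$,
\[
 \|\varpi_r\|^2=\int(\Omega-1)^2\,\frac{2M}\eta\Bigl(\frac C{1-B^2}\Bigr)^2\varpi\dd x
 \le K\int\varphi(\Omega)e^{2|x|}\varpi\dd x.
\]
By H\"older's inequality and the exponential moments, the right side is at most $K'\cE^{1-1/j}$ for any fixed $j$ and all large $r$. Choose $j$ with $(3/2+\delta)(1-1/j)\ge3/2$. Then $\|\varpi_r\|\le K'e^{-3r/4}$. Integrating from $r$ to $\infty$ proves the lemma, since $\varpi\to\varpi_*$ pointwise.
\end{proof}

\begin{proposition}\label{prop:unique}
Any two limits of type $1$ have the same $\tau_+$ and the same $\gamma$.
\end{proposition}

\begin{proof}
We return to the variables of \eqref{eq:ysystem}. Label the limits so that $\tau_{+,1}\le\tau_{+,2}$, and put
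\[
 \Gamma_i=\int\Pi_i\dd y,\qquad
 \Delta(\tau)=\int\Bigl(\frac1{\Sigma_2}-\frac1{\Sigma_1}\Bigr)(\Pi_1-\Pi_2)\dd y.
\]
Both $\Sigma_i$ equal $1-y^2$ for $\tau\le\tau_{+,1}$, so $\Delta$ vanishes there. Using \eqref{eq:ysystem} and integrating by parts twice gives
\begin{equation}\label{eq:pair}
 \Delta'=(\gamma_1-\gamma_2)(\Gamma_1-\Gamma_2)+\int\frac{(\Sigma_1-\Sigma_2)^2}{\Sigma_1\Sigma_2}(p_1+p_2)\dd y.
\end{equation}
To justify this, note that on compact time intervals $\Sigma_i$ is comparable to $1-y^2$, its derivative is bounded, and $p_i\le K'(1-y^2)^{-1/2}$. Hence $|\Pi_{i,y}|\le K'(1-y^2)^{-1/2}$ and $\Pi_i\le K'(1-y^2)^{1/2}$. So the integrals converge and the boundary terms vanish.

The first term in \eqref{eq:pair} is zero for $\tau>\tau_{+,2}$. On $(\tau_{+,1},\tau_{+,2})$ it is nonnegative, because $\gamma_1\le1=\gamma_2$ and $\Gamma_1=\tau\le\Gamma_2$. Thus $\Delta$ is nonnegative and nondecreasing.

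For large $\tau$, Lemmas~\ref{lem:concave} and~\ref{lem:limit} give $\Sigma_i\ge(1-y^2)/\sqrt{2\tau}$ and $p_i\ge\sqrt\tau/K$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:rate} yield
\[
 \Delta^2\le\Delta'\int\frac{(\Pi_1-\Pi_2)^2}{\Sigma_1\Sigma_2(p_1+p_2)}\dd y
 \le K\tau^{5/2}\|\varpi_1-\varpi_2\|^2\Delta'\le K'\tau\Delta'.
\]
If $\Delta$ were ever positive, then $(1/\Delta)'\le-1/(K'\tau)$ for all large $\tau$. This is impossible for a positive function, so $\Delta\equiv0$. Now \eqref{eq:pair} gives $\Sigma_1=\Sigma_2$, and \eqref{eq:ysystem} gives $\gamma_1=\gamma_2$ almost everywhere. By Lemma~\ref{lem:derivatives}, $\gamma_i$ is strictly decreasing after $\tau_{+,i}$, and it is constant before that time. Hence $\tau_{+,1}=\tau_{+,2}$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We return to the overlap coordinate $q$. The computation for the upper atom adapts the zero-field arguments of \cite{Chen} and \cite[Appendix B]{L}. Lemma~\ref{lem:slope} makes it available in every field.

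\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Since $\gamma'=\beta f$, the bounds for $f$ and $q_+$ are Lemmas~\ref{lem:derivatives} and~\ref{lem:scale}.

For the lower atom we may assume $H>0$. In the notation of \eqref{eq:mu},
\[
 \beta a_-=\mu\lambda^2/c_0\asymp(1-q_-)^{-1/2}\,\E_\rho u^2.
\]
The density of $\rho$ is proportional to $A^2e^{-dv^2/2}\cosh\alpha v$, with $\alpha<1$ and $e^{-v^2}\le A\le\sech^2v$. Since $\tanh|v|\le|u|\le|v|$, it follows that $\E_\rho u^2\asymp1/(1+d)$. Finally, \eqref{eq:scale} gives $1+d\asymp1/q_-$.

At $q_+$, put $m_+=1-a_+$. The identity $F=2\gamma G$ reads $2\E_\rho B^2=m_+\E_\rho(1-B^2)$. Combining it with \eqref{eq:ibp} for $\phi=B$ gives
\begin{equation}\label{eq:top}
 \frac2{m_+}=4-\frac{\E_\rho[B\ell]}{\beta\E_\rho B^2}.
\end{equation}
By Lemma~\ref{lem:slope}, $\ell\le\beta m_+B$ on $x\ge0$. Equality cannot hold everywhere, since $p$ is integrable. Thus $2/m_+>4-m_+$, and so $m_+<2-\sqrt2$.
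\end{proof}

\begin{lemma}\label{lem:field}
For each $H_0<\infty$ there is $K'$ such that, if $H\le H_0$ and $\beta>K'$, then $(\beta,H)$ is broken and $1-q_-\ge1/K'$.
\end{lemma}

\begin{proof}
We may assume $H>0$. Let $q_-$ be the least support point, whether or not $(\beta,H)$ is broken. At this point $X$ has law $\mathcal N(H,q_-)$, and Lemma~\ref{lem:concave} gives
\[
 1\ge\E C^2\ge(\E C)^2\ge\lambda^2(1-q_-)^2.
\]
If $\lambda\ge2$, then $q_-\ge1/2$, and the density of $X$ is bounded below on $[-1,1]$ in terms of $H_0$. Then \eqref{eq:basic} gives $1\ge\E C^2\ge\lambda/K'$. Thus $\lambda$ is bounded at $q_-$. For a point mass $\lambda=\beta$, so $(\beta,H)$ is broken when $\beta$ is large. The bound on $1-q_-$ now follows from \eqref{eq:scale}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
If (i) failed, there would be counterexamples $(\beta_n,H_n,q_n)$ with $R=n$. The scales $\theta_n=1-q_n$ then define a sequence of type $\infty$. By Lemma~\ref{lem:limit} and Proposition~\ref{prop:liouville}, $\gamma_n(1)\to c_*$ and $\gamma_n'(1)\to-c_*/2$ along a subsequence. This is a contradiction.

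For (ii), take $\theta_n=\beta_n^{-2}$. The sequence has type $1$, and $\gamma_n(\tau)=\nu([0,1-\tau/\beta_n^2])$. By Proposition~\ref{prop:unique}, all subsequential limits of all such sequences share the same $\tau_+$ and $\gamma$. Call them $\tau_*$ and $m_*$. The functions $\gamma_n$ are uniformly Lipschitz to the right of $\tau_{+,n}$, so $a_+\to a_*:=1-m_*(\tau_*+)$. Theorem~\ref{thm:uniform} gives $a_*\ge\sqrt2-1$. The identity \eqref{eq:top} passes to the limit, where $B\ell\ge0$ by Lemma~\ref{lem:limit}(c). Hence $a_*\le1/2$. The final assertion follows from Lemma~\ref{lem:field}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Fix $H$, and write $\gamma_\beta$ for the positive-temperature order parameter. For large $\beta$, Lemmas~\ref{lem:field} and~\ref{lem:scale} give $\gamma_\beta(q)\le\sqrt{2/(1-q)}$ on $[0,1)$. By Helly's theorem and dominated convergence, the family is precompact in $L^1$.

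The value $\Phi(0,H)$ is Lipschitz in $\gamma\in L^1$, uniformly in $\beta$ \cite{ACground}. Replacing $\beta^{-1}\log\cosh\beta x$ by $|x|$ changes it by at most $\beta^{-1}\log2$. Every bounded zero-temperature competitor is admissible for all large $\beta$, and such competitors are dense in $L^1$. Hence every limit point minimizes the zero-temperature functional. By uniqueness, $\gamma_\beta\to\gamma_\infty$.

Pass to a subsequence along which $q_-\to q_0$. Lemma~\ref{lem:field} gives $q_0<1$, and $q_0=0$ if $H=0$. If $H>0$, then \eqref{eq:basic} and $\lambda^2\ge1/2$ give
\[
 q_-=\E B^2\ge\tfrac12B(q_-,H)^2\ge\tfrac12\Bigl(\int_0^{H/\sqrt2}e^{-v^2}\dd v\Bigr)^2,
\]
so $q_0>0$. Clearly $\gamma_\infty=0$ on $[0,q_0)$. Since $q_+\to1$, Lemma~\ref{lem:derivatives} gives convergence in $C^\infty_{\rm loc}(q_0,1)$, with derivative bounds that are uniform up to $q_0$. Thus $\gamma_\infty$ is smooth on $[q_0,1)$, and $\beta a_-\to\gamma_\infty(q_0)$. The two-sided bounds now follow from Theorem~\ref{thm:uniform}. The limits as $q\uparrow1$ follow by letting $\beta\to\infty$ in Theorem~\ref{thm:scaling}(i).
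\end{proof}

\end{document}
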